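\documentclass[12pt]{article}
\usepackage{amsmath, amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\renewcommand{\Re}{\mathop{\mathrm{Re}}}
\renewcommand{\Im}{\mathop{\mathrm{Im}}}
\newcommand{\Av}{\mathop{\mathrm{Av}}}
\newcommand{\supp}{\mathop{\mathrm{supp}}}
\newcommand{\norm}[1]{\left\Vert #1 \right\Vert}
\newcommand{\tn}[1]{|\!|\!| #1 |\!|\!|}
\newcommand{\jx}{\langle x \rangle}
\newcommand{\e}{\varepsilon}
\newcommand{\la}{\lambda}
\newcommand{\ka}{\kappa}
\newcommand{\F}{\mathcal{F}}
\newcommand{\I}{\mathcal{I}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\Lin}{\mathcal{L}}
\newcommand{\Mor}{\mathcal{P}}
\newcommand{\Res}{\mathcal{R}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\Pc}{P_{\mathrm c}}
\newcommand{\Pb}{P_{\mathrm b}}
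\newcommand{\Nb}{\mathcal{N}_{\mathrm b}}
\newcommand{\loc}{_{\mathrm{loc}}}
\newcommand{\wh}{\widehat}
\newcommand{\myproof}{\noindent {\bf Proof.}\quad}
\newcommand{\myendproof}{\hspace*{\fill}{{\bf \small Q.E.D.}} \vspace{10pt}}

\begin{document}

\title{\bf Asymptotic Dynamics of a Trapped Bose Gas:\\[4pt]
\large Evaporation and Condensation in the Ground State}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study the Schr\"odinger evolution of $N$ bosons in a potential well of
finite depth in $\R^3$, with a weak repulsive mean field interaction. The
well may have any finite number of bound states, subject to a resonance
condition and to the Fermi golden rule. We prove that, as $N\to\infty$,
every state of bounded energy per particle relaxes. There are two stages:
1.~On a time scale independent of $N$, the particles which stay near the
well condense into a nonlinear bound state. 2.~During all but a vanishing
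fraction of any time interval of length at least $N$, this bound state is
the ground state. The second stage is a quantum effect. In contrast with
the nonlinear Schr\"odinger equation, there are no exceptional initial data.
\end{abstract}

\section{Introduction}

Let $H_0=-\Delta+V$, where $V$ is a real Schwartz function on $\R^3$. Let
$w$ be a radial Schwartz function which is non-increasing in $|x|$. We
consider $N$ bosons with Hamiltonian
\begin{equation}\label{HN}
H_N=\sum_{i=1}^N \big(-\Delta_i+V(x_i)\big)+\frac{\la}{N}\sum_{i<j}w(x_i-x_j),
\end{equation}
where $\la>0$ is small and independent of $N$. We want to describe
$\Psi_t=e^{-itH_N}\Psi$ at large times, for an arbitrary normalized
symmetric wave function $\Psi$.

At fixed $t$, the limit $N\to\infty$ leads to the nonlinear Schr\"odinger
equation of Hartree type
\begin{equation}\label{Har}
i\partial_t u=H_0u+\la\,(w*|u|^2)\,u .
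\end{equation}
Suppose that the negative eigenvalues $e_0<e_1<\dots<e_d$ of $H_0$ are
simple, with $d\ge1$ and real normalized eigenfunctions $\phi_j$. Let $\Pb$
be the projection onto their span and $\Pc=1-\Pb$. From each $\phi_j$ there
bifurcates a family of nonlinear bound states, that is, of solutions to
\[
H_0Q+\la\,(w*|Q|^2)\,Q=EQ .
\]
The family $j=0$ consists of the nonlinear ground states. We write them as
$Q_a$, with parameter $a=\norm{\Pb Q_a}^2$. The other families are the
excited states.

For the cubic equation with two bound states, Tsai and Yau \cite{TY1}
proved that a solution near a ground state radiates its excited component
and converges to a ground state. Does the many body system relax in this
way? Does it do so from every initial state, so that a condensate is
\emph{produced} by the unitary dynamics? The mean field limit does not
answer these questions. Its error bounds are in general useful only for
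$t\le c\log N$. Moreover, the answer to the second question is negative for
\eqref{Har}, whose excited states never decay. We shall show that for
\eqref{HN} both answers are positive.

To state the hypotheses we need some notation, taken from Cuccagna and
Maeda \cite{CM2}. An \emph{index} is a vector $m\in\Z^{d+1}$ with
$\sum_j m_j=1$. Put $|m|=(|m_0|,\dots,|m_d|)$, $\deg m=\sum_j|m_j|$ and
$m\cdot e=\sum_j m_je_j$. The unit vectors are denoted by $\delta_j$. We call
$m$ \emph{resonant} if $m\cdot e>0$. We say that $m$ \emph{dominates} $n$ if
$|n|\le|m|$ in each component and $|n|\ne|m|$. The indices which dominate no
resonant index form a finite set $\I$. Let $\I_+$ be its resonant part,
$\I_-=\I\setminus\I_+$, and $p=\max_{\I_+}\deg m$. Starting from
$\phi_{\delta_j}=\phi_j$, define by induction on the degree
\begin{equation}\label{Gm}
G_m=\sum_{\substack{a,b,c\in\I_-,\ a-b+c=m\\ |a|+|b|+|c|=|m|}}
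\big(w*(\phi_a\phi_b)\big)\phi_c ,\qquad
\phi_m=-(H_0-m\cdot e)^{-1}G_m .
\end{equation}
The second formula is used only for $m\in\I_-$ with $\deg m\ge3$.

\medskip\noindent
{\bf Assumption A1}: Resonance condition. We have $2e_1>e_0$. The numbers
$m\cdot e$, $m\in\I$, are distinct and nonzero, and
\begin{equation}\label{FGR}
\Gamma_m:=\Big(G_m,\ \Im\frac1{H_0-m\cdot e-i0}\,G_m\Big)>0
\qquad\text{for all } m\in\I_+ .
\end{equation}

\noindent
{\bf Assumption A2}: Zero is neither an eigenvalue nor a resonance of $H_0$.

\medskip
For $d=1$, Assumption A1 reduces to $2e_1>e_0$ together with \eqref{FGR} for
the single function $G=\phi_1\,w*(\phi_0\phi_1)$ at the energy $2e_1-e_0$.
With $w$ replaced by a delta function this is the resonance condition of
\cite{TY1}, and for general $d$ the condition \eqref{FGR} becomes the Fermi
golden rule of \cite{CM2}. By continuity, if $V$ satisfies the latter for the
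cubic equation, then \eqref{FGR} holds for $w(x/\ell)$ whenever $w\ne0$ and
$\ell$ is small.

Let $\gamma^{(k)}_\Psi$ be the $k$-particle reduced density matrix of
$\Psi$, with trace one. Since some particles escape to infinity, we use the
local trace norm
\[
\norm{\gamma}\loc=\mathrm{Tr}\,\big|(\jx^{-4})^{\otimes k}\,\gamma\,
(\jx^{-4})^{\otimes k}\big| ,\qquad \jx=\sqrt{1+|x|^2}.
\]
Write $\Pi_k(u)=|u^{\otimes k}\rangle\langle u^{\otimes k}|$. Let
$\Nb=\sum_i(\Pb)_i$ be the number of trapped particles, and let $\mu_\Psi$ be
the probability distribution of $\Nb/N$ in the state $\Psi$. Finally, let
$\mathcal B_N$ be the set of normalized symmetric $\Psi\in H^1(\R^{3N})$ with
$(\Psi,H_N\Psi)\le C_0N$.

\begin{theorem}\label{main}
Assume A1 and A2. There is $\la_0>0$ such that the following statements
hold for every $0<\la\le\la_0$, every $C_0>0$ and every $k\ge1$.

$(1)$ {\bf [Condensation]}\quad For all $N\ge k$, $T>0$ and
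$\Psi\in\mathcal B_N$ there are probability measures $\pi_t$ on the set of
nonlinear bound states such that
\begin{equation}\label{part1}
\frac1T\int_0^T\Big\|\gamma^{(k)}_{\Psi_t}-\int\Pi_k(Q)\,d\pi_t(Q)\Big\|\loc dt
\le C\Big(\frac1N+\frac1T\Big)^{1/(2p)} .
\end{equation}
The constant $C$ does not depend on $N$, $T$ or $\Psi$.

$(2)$ {\bf [Selection of the ground state]}
\begin{equation}\label{part2}
\lim_{N\to\infty}\ \sup_{\Psi\in\mathcal B_N}\ \sup_{T\ge N}\
\frac1T\int_0^T\Big\|\gamma^{(k)}_{\Psi_t}
-\int_0^1\Pi_k(Q_a)\,d\mu_{\Psi_t}(a)\Big\|\loc dt=0 .
\end{equation}
\end{theorem}

Thus at most times the only macroscopic information left near the well is
the fraction $a$ of trapped particles. Given $a$, these particles are
completely condensed in $Q_a$. The condensate is macroscopic whenever the
energy per particle is negative. Indeed $H_N\ge e_0\Nb$, so for all $t$
\begin{equation}\label{fraction}
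\int_0^1 a\,d\mu_{\Psi_t}(a)\ \ge\ \frac{(\Psi,H_N\Psi)}{Ne_0}.
\end{equation}
For example, distribute the particles among the levels
$\phi_1,\dots,\phi_d$ in any way, with arbitrary correlations, and leave
$\phi_0$ empty. Then a ground state condensate forms, and on average it
contains at least a fraction $e_d/e_0-O(\la)$ of the particles.

The theorem also has a spectral consequence. For eigenfunctions the time
average can be dropped. Hence \emph{all} eigenfunctions of $H_N$ in
$\mathcal B_N$, including those embedded in the continuous spectrum, are
locally condensed in the ground states as $N\to\infty$. The excited states
of \eqref{Har} do not arise as limits of eigenfunctions.

Some comments on the scope of the result are in order. The time average
cannot be removed from a statement that is uniform in $\Psi$, because
$\mathcal B_N$ is invariant under the flow. In part (2), $T$ must grow with
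$N$: if $\Psi=Q^{\otimes N}$ with $Q$ a normalized excited state, the gas
stays condensed in $Q$ up to time $c\log N$, see \cite{RS,KP}. In particular
the limits $N\to\infty$ and $T\to\infty$ do not commute. We expect that
$T/\log N\to\infty$ is sufficient, but we do not prove this. The theorem
concerns the mean field scaling at small coupling. It makes no claim about
the Gross--Pitaevskii limit or the thermodynamic limit.

Radiation damping for nonlinear waves goes back to Sigal \cite{Si},
Buslaev and Perelman \cite{BP} and Soffer and Weinstein \cite{SW1}. After
\cite{TY1}, the decay of excited states and the selection of the ground state
were studied for two bound states in \cite{TY2,SW2}, and solutions converging
to an excited state were constructed in \cite{TY3}. Cuccagna and Maeda
\cite{CM1,CM2} proved, for any number of bound states, that small solutions
converge to a single nonlinear bound state, possibly an excited one. All
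these works treat the nonlinear equation.

For many body systems, condensation is known in ground states
\cite{LS,LNR}, and it is known to be \emph{preserved} by the evolution of an
initially condensed state \cite{He,EY,RS,KP}. General initial states are
treated on bounded time intervals in \cite{AN}. Bounds uniform in time were
obtained in \cite{DL} for a condensate which disperses. The formation of a
condensate has been proved for a kinetic equation \cite{EV}. Closest in
spirit to our result is the work of Lenzmann and Lewin \cite{LL}, who use a
virial estimate to bound the time averaged number of electrons near a
nucleus. We know of no earlier proof that an isolated many body system
condenses from arbitrary initial states.

We now outline the proof. It does not compare $\Psi_t$ with solutions of
\eqref{Har}. We work with the Heisenberg equation of the field operator, in
which $h=\la/N$ plays the role of Planck's constant. We subtract from the
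field the quantization of the refined profile of \cite{CM2}, and call the
remainder the dispersive wave.

The first step bounds the time averages of the dispersive wave near the
well, and of the resonant monomials in the bound state amplitudes, by
$h^{1/2}+T^{-1/2}$. We use only $L^2$ estimates, since they remain valid for
functions with values in Fock space. A Morawetz estimate at a large radius
controls the outgoing flux; this is where repulsion is needed. The Fermi
golden rule is then used by testing against a generalized eigenfunction, as
in \cite{KMM}. This step gives part (1). For $T\ge N$ it also shows that the
state is localized at the quantum scale $h^{1/2}$.

The second step shows that such a localization is impossible at an excited
state. There the linearized equation has a growing mode, as found in
\cite{TY3} for the cubic equation. We construct from it an observable $Z$
with $\dot Z\approx\ka Z$, $\Re\ka>0$. Near-stationarity forces
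$Z=o(h^{1/2})$. The conjugate observable is $O(h^{1/2})$ by the first step,
and this contradicts the uncertainty principle. The argument uses a
logarithmic escape function, a device from the semiclassical theory of
hyperbolic trapped sets \cite{Sj,BZ}.

The remaining sections are the following.
\begin{verse}
Section 2. Set-up and notation

Section 3. Two properties of the linear operators

Section 4. Main terms in the Heisenberg equations

Section 5. Bounds on the dispersive wave

Section 6. Normal form at an excited state

Section 7. Depletion of the excited states

Section 8. Reduced density matrices
\end{verse}

\section{Set-up and notation}

We multiply $u$ by $\e=\sqrt\la$, so that \eqref{Har} becomes
\begin{equation}\label{Har1}
i\partial_tu=H_0u+F(u),\qquad F(u)=(w*|u|^2)u ,
\end{equation}
with $u$ of size $\e$. The Schwartz space is denoted by $\mathcal S$.

\subsection{A family of approximate solutions}

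For $z\in\C^{d+1}$ let $z^m$ be the product of the factors $z_j^{m_j}$ with
$m_j\ge0$ and $\bar z_j^{\,-m_j}$ with $m_j<0$.

If $j<k$, the index $(n+1)\delta_k-n\delta_j$ is resonant for large $n$. An
index of large degree has a large positive entry and a large negative entry,
so it dominates one of these. Hence $\I$ is finite. It also follows that
\begin{equation}\label{pair}
\text{for all $j\ne k$ there is $m\in\I_+$ supported on $\{j,k\}$.}
\end{equation}
An index outside $\I$ dominates an element of $\I_+$, and their degrees
differ by at least two, since degrees are odd. All indices of degree at most
three lie in $\I$. By A1, $2\delta_j-\delta_0\in\I_+$ for every $j\ge1$.

The next lemma is the refined profile of \cite{CM2}, adapted to
\eqref{Har1}.

\begin{lemma}\label{profile}
Near $z=0$ there are smooth maps $\Phi(z),S(z)\in\mathcal S$, and smooth real
functions $E_j=e_j+O(|z|^2)$ of $(|z_0|^2,\dots,|z_d|^2)$, with the following
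properties. We have $\Phi(z)=\sum_jz_j\phi_j+O(|z|^3)$,
$\Phi(e^{i\theta}z)=e^{i\theta}\Phi(z)$ and $\Phi(\bar z)=\overline{\Phi(z)}$.
If $\D$ is the derivative along the flow $\dot z_j=-iE_jz_j$, then
\begin{equation}\label{Phi}
H_0\Phi+F(\Phi)=i\D\Phi+S,\qquad
S=\sum_{m\in\I_+}z^mG_m+O\Big(|z|^2\sum_{m\in\I_+}|z^m|\Big).
\end{equation}
\end{lemma}

\myproof
Put $\mathbf I=(|z_j|^2)_j$. We look for
$\Phi=\sum_{m\in\I_-}z^m\varphi_m(\mathbf I)$ with real $\varphi_m$. Then
$F(\Phi)=\sum_m z^mg_m$, where
\[
g_m=\sum_{a-b+c=m}\mathbf I^{(|a|+|b|+|c|-|m|)/2}\,
\big(w*(\varphi_a\varphi_b)\big)\varphi_c .
\]
We solve
\[
(H_0-m\cdot E)\varphi_m+g_m=0\quad(m\in\I_-),\qquad
(\phi_j,\varphi_{\delta_j})=1
\]
in $H^2$ with a small exponential weight. At $\mathbf I=0$ the function $g_m$
involves only indices of lower degree, and \eqref{Gm} gives a solution with
$E=e$. The linearization at this solution is triangular with respect to the
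degree. Its diagonal blocks are invertible. For $m=\delta_j$, where the
unknowns are $\varphi_{\delta_j}$ and $E_j$, this holds because $e_j$ is
simple. For the other $m\in\I_-$ it holds because $m\cdot e$ is negative and
not an eigenvalue. The implicit function theorem now applies, and elliptic
regularity gives smoothness with values in $\mathcal S$. Finally
$S=\sum_{m\notin\I_-}z^mg_m$ has the stated form by the remarks above.
\myendproof

Since $S$ vanishes on the coordinate axes, the functions $\Phi(z_j\delta_j)$
are the nonlinear bound states of \eqref{Har1}. The map
$z\mapsto\zeta=((\phi_j,\Phi(z)))_j$ is a diffeomorphism near $0$, with
$\zeta=z+O(|z|^3)$. We use it to regard functions of $z$ as functions of
$\zeta$. The symbols $\partial_j$ and $\bar\partial_j$ denote derivatives in
$\zeta_j$ and $\bar\zeta_j$. Put $q=\Pc\Phi=O(|z|^3)$.

\subsection{Quantization}

Let $\F$ be the bosonic Fock space over $L^2(\R^3)$. Put $h=\la/N$, and let
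$\psi(x)$ be $\sqrt h$ times the annihilation operator at $x$. Let $\HH$ be
the second quantized Hamiltonian with one body part $H_0$ and pair potential
$hw$. It equals $H_N$ on the $N$-particle sector. With the notation
$\dot X=i[\HH,X]$ we have
\begin{equation}\label{Heis}
i\dot\psi=H_0\psi+F(\psi),\qquad
F(\psi)(x)=\int w(x-y)\psi^*(y)\psi(y)\,dy\ \psi(x).
\end{equation}
Only sectors with $n$ particles and $|n-N|$ bounded will occur, and all
operator norms refer to these sectors. A field such as $\psi$ is viewed as a
map from $\F$ to $L^2(\R^3;\F)$. Thus $\norm\psi\le2\e$ for large $N$.

\emph{Convention.} We fix $\la$ before taking $N$ large. In Sections 4 and
5, $C$ denotes a constant depending only on $V$ and $w$, and $C_R$ may also
depend on a radius $R$. The constants in $O(h^\alpha)$ and $O(T^{-\alpha})$
may depend on everything except $N$, $T$ and $\Psi$. For fields,
$O(h^\alpha)$ is meant with any polynomial weight in $x$.

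The splitting $1=\Pb+\Pc$ gives $\F=\F_{\rm b}\otimes\F_{\rm c}$. The
operators $\wh\zeta_j=(\phi_j,\psi)$ act on the first factor, with
$[\wh\zeta_j,\wh\zeta_k^*]=h\delta_{jk}$, and $\psi_{\rm c}=\Pc\psi$ acts on
the second. For $f\in C_0^\infty(\C^{d+1})$ let
\[
\wh f=(\pi h)^{-d-1}\int f(\zeta)\,|\zeta\rangle\langle\zeta|\,d\zeta
\]
be the anti-Wick quantization on $\F_{\rm b}$, where $|\zeta\rangle$ are the
coherent states. Our symbols satisfy $f(e^{i\theta}\zeta)=e^{il\theta}f(\zeta)$
for some $l$, so $\wh f$ lowers the particle number by $l$. For a unit vector
$\Psi$ we have $(\Psi,\wh f\Psi)=\int f\,d\nu_\Psi$ with a probability measure
$\nu_\Psi$, the Husimi measure. If $\Nb\Psi=n\Psi$, then $|\zeta|^2/h$ has the
Gamma distribution with parameter $n+d+1$. Hence
$\nu_\Psi(|\zeta|>2\e)=O(h^\infty)$, and for Lipschitz $g$
\begin{equation}\label{Gamma}
\int g(|\zeta|^2/\la)\,d\nu_\Psi=\int g\,d\mu_\Psi+O(h^{1/2}).
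\end{equation}
Functions of $z$ are multiplied, before quantization, by a radial cutoff
which equals one for $|\zeta|\le3\e$. We omit this cutoff from the notation.
Terms supported in $|\zeta|>2\e$ are $O(h^\infty)$.

We use the standard semiclassical calculus in finite dimensions
\cite[Chapters 4 and 13]{Zw}:
\begin{equation}\label{calc}
\begin{gathered}
\wh f\,\wh g=\wh{fg}+O(h),\qquad
[\wh f,\wh g]=h\,\wh{\{f,g\}}+O(h^2),\\
\{f,g\}=\sum_j\big(\partial_jf\,\bar\partial_jg-\bar\partial_jf\,\partial_jg\big).
\end{gathered}
\end{equation}
The errors are controlled by finitely many derivatives of the symbols. In
particular
\begin{equation}\label{husimi}
\|\wh f\Psi\|^2=\int|f|^2d\nu_\Psi+O(h),\qquad
\|\wh f\|\le\sup_{|\zeta|\le2\e}|f|+O(h^{1/2}).
\end{equation}
These formulas extend to symbols with values in $\mathcal S$ by expansion in
Hermite functions, since the coefficients decrease rapidly.

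A \emph{local observable} is a sum of products of a bounded number of factors
of the types
\[
\wh f,\qquad (g,\psi_{\rm c}),\qquad (g,\psi_{\rm c})^*,\qquad
\int g\,\psi_{\rm c}^*\psi_{\rm c}\,dx\qquad(g\in\mathcal S).
\]
We allow the rapidly convergent series that come from Hermite expansions of
$\mathcal S$-valued symbols and of Schwartz kernels such as $g(x)w(x-y)$. A
local observable is $O(1)$. By \eqref{calc} and the canonical commutation
relations, its commutator with another local observable, or with $\psi$, is
$O(h)$. So factors may be reordered at the cost $O(h)$.

We define the \emph{dispersive wave} by
\begin{equation}\label{eta}
\eta=\psi_{\rm c}-\wh q,\qquad\text{so that}\qquad
\Pb\eta=0,\quad \psi=\wh\Phi+\eta+O(h^\infty),\quad\norm\eta\le3\e .
\end{equation}
The commutators of $\eta$ with local observables are $O(h)$, and
$[\eta(x),\eta(y)]=[\wh q(x),\wh q(y)]=O(h)$.

\subsection{Time averages}

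Fix $\Psi\in\mathcal B_N$ and $T\ge1$. We may assume that $\Psi$ has bounded
spectral support, because our final estimates depend on $\Psi$ only through
$C_0$. Then $\Psi_t$ is smooth in $t$ with values in every Sobolev space,
which justifies the computations below. Put
\[
\Av[X]=\frac1T\int_0^T(\Psi_t,X\Psi_t)\,dt,\qquad
\tn X=\Av[X^*X]^{1/2},\qquad \nu=\frac1T\int_0^T\nu_{\Psi_t}\,dt .
\]
We have $|\Av[\dot X]|\le2\norm X/T$. For a local observable,
$[X,X^*]=O(h)$, and therefore
\begin{equation}\label{adj}
\tn{X^*}\le\tn X+O(h^{1/2}).
\end{equation}
The two quantities to be estimated are
\[
L=\tn{\jx^{-4}\eta},\qquad A=\sum_{m\in\I_+}\tn{\wh{z^m}} .
\]

\section{Two properties of the linear operators}

Under A2 the limiting absorption principle \cite{JK} states that
\begin{equation}\label{LAP}
\sup_{\Im\tau>0}\norm{\jx^{-4}(H_0-\tau)^{-1}\Pc\jx^{-4}}<\infty .
\end{equation}
Moreover, this operator function extends to the positive real axis as a $C^1$
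function of $\tau$.

\subsection{Local smoothing}

\begin{lemma}\label{smooth}
Let $y(t,x)$ take values in a Hilbert space and solve
$i\partial_ty=H_0y+f_1+f_2$, where $f_1$ is supported in $|x|\le2R$ and
$R\ge1$. Then, with norms in $L^2([0,T]\times\R^3)$,
\[
\norm{\jx^{-4}\Pc y}\le C\Big(\norm{y(0)}_{L^2(\R^3)}+R^{1/2}\norm{f_1}
+\norm{\jx^4f_2}\Big).
\]
\end{lemma}

\myproof
The kernel of $(-\Delta-\tau)^{-1}$ is bounded by $|x-x'|^{-1}$. So the
Hilbert--Schmidt norm of $\jx^{-4}(-\Delta-\tau)^{-1}1_{|x|\le2R}$ is at most
$CR^{1/2}$. By \eqref{LAP} and the resolvent identity, the operator
$\jx^{-4}\Pc(H_0-\tau)^{-1}1_{|x|\le2R}$ has norm at most $CR^{1/2}$. The
Duhamel terms are now bounded by Plancherel's theorem in $t$. The homogeneous
term is bounded by \eqref{LAP} and Kato's smoothing theorem \cite{K}. For
vector valued $y$, sum the squared estimates over an orthonormal basis.
\myendproof

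\subsection{The growing mode at an excited state}

Fix $j\ge1$. For small $I>0$ let $Q=\Phi(\sqrt I\,\delta_j)$, and let $E$ be
its frequency. Substituting $u=e^{-iEt}(Q+v)$ into \eqref{Har1} gives, to first
order, $\dot v=\Lin v$ with
\[
\Lin v=-i\big\{(H_0-E+w*Q^2)v+J(v+\bar v)\big\},\qquad Jv=Q\,w*(Qv).
\]

\begin{lemma}\label{mode}
There is $I_0>0$ such that for $0<I<I_0$ there are $\ka(I)\in\C$ and
$y_1,y_2\in\mathcal S$, depending smoothly on $I$, with the following
properties. The functional $\ell_I(v)=\int(y_1v-y_2\bar v)\,dx$ satisfies
\[
\ell_I(\Lin v)=\ka\,\ell_I(v),\qquad \Re\ka>0,\qquad
\ell_I(iQ)=\ell_I(\partial_IQ)=0 .
\]
Moreover $\Pb y_1=O(I)$ and $\Pb y_2=\phi_0+O(I)$.
\end{lemma}

\myproof
Let
\[
W=\begin{bmatrix}w*Q^2+J&J\\J&w*Q^2+J\end{bmatrix},\qquad
\sigma=\begin{bmatrix}1&0\\0&-1\end{bmatrix},\qquad
y^0=\begin{bmatrix}0\\\phi_0\end{bmatrix}.
\]
If $y=(y_1,y_2)$ solves $(H_0-E+W)y=\tau\sigma y$, then
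$\ell_I\circ\Lin=-i\tau\ell_I$. So we need a solution with $\Im\tau>0$.

Let $\Omega=\{\Im\tau\ge0,\ |\tau-(e_j-e_0)|\le r\}$ with $r$ small, and let
$P_0$ be the projection onto $\phi_0$. Since $2e_j-e_0>0$, the operator
\[
\Res(\tau)=\mathrm{diag}\big((H_0-E-\tau)^{-1},\ (H_0-E+\tau)^{-1}(1-P_0)\big)
\]
is bounded and $C^1$ on $\Omega$ in the weighted norm of \eqref{LAP}. Also
$\|\jx^4W\jx^4\|=O(I)$. Put $y=(1+\Res(\tau)W)^{-1}y^0$. The eigenvalue
equation then reduces to its component along $y^0$, which reads
\[
\tau=\Theta(\tau):=E-e_0-(y^0,Wy).
\]
The Neumann series gives
\[
\Theta(\tau)=E-e_0-(y^0,Wy^0)+(Wy^0,\Res(\tau)Wy^0)+O(I^3).
\]
The vector $Wy^0$ is real. Its first component is $IG_m+O(I^2)$ with
$m=2\delta_j-\delta_0$. Hence $\Im\Theta=I^2(\Gamma_m+O(r)+O(I))>0$ on
$\Omega$. Furthermore $\Theta=e_j-e_0+O(I)$ and $\Theta'=O(I^2)$. So $\Theta$
is a contraction of $\Omega$, and its fixed point has $\Im\tau>0$.

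The resolvent at a non-real point preserves $\mathcal S$, so $y\in\mathcal S$
by a bootstrap. Smoothness in $I$ follows from the implicit function theorem,
and the bounds on $\Pb y$ follow from the formula for $y$. Finally
$\Lin(iQ)=0$ and $\Lin\partial_IQ=-(\partial_IE)\,iQ$. Since $\ka=-i\tau\ne0$,
the functional $\ell_I$ vanishes on both vectors.
\myendproof

\section{Main terms in the Heisenberg equations}

Put $B=F(\wh\Phi+\eta)-F(\wh\Phi)$. By \eqref{Phi}, \eqref{Heis} and
\eqref{calc},
\begin{equation}\label{psi}
i\dot\psi=i\,\wh{\D\Phi}+H_0\eta+\wh S+B+O(h).
\end{equation}
Apart from terms acting on $\F_{\rm c}$ alone, $h\HH$ is a polynomial in
$\wh\zeta$ and $\wh\zeta^*$ whose coefficients are local observables on
$\F_{\rm c}$. By \eqref{calc} and the Leibniz rule, the derivative of $\wh f$
is therefore given by the chain rule, up to $O(h)$. Inserting the $\Pb$ part
of \eqref{psi}, we obtain
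\begin{equation}\label{chain}
\dot{\wh f}=\wh{\D f}+\sum_j\big(\wh{\partial_jf}\,r_j
+\wh{\bar\partial_jf}\,r_j^*\big)+O(h),\qquad r_j=-i(\phi_j,\wh S+B).
\end{equation}
We take $f=q$ and subtract from the $\Pc$ part of \eqref{psi}. This gives
\begin{equation}\label{eta0}
i\dot\eta=H_0\eta+\Pc(\wh S+B)-i\sum_j\big(\wh{\partial_jq}\,r_j
+\wh{\bar\partial_jq}\,r_j^*\big)+O(h).
\end{equation}
The only term of $B$ which is not localized near the well is $U\eta$, where
\[
U(x)=\int w(x-y)\,\eta^*(y)\eta(y)\,dy .
\]
The operator $U(x)$ is self-adjoint, smooth in $x$, and
$\norm{U(x)}\le C\e^2$.

\begin{lemma}\label{eqs}
We have
\begin{align}
i\dot\eta&=(H_0+U)\eta+\sum_{m\in\I_+}\wh{z^m}\,\Pc G_m+\Xi,\label{eta1}\\
i\,\dot{\wh{z^m}}&=(m\cdot e)\,\wh{z^m}+\xi_m\qquad(m\in\I_+),\label{zm}
\end{align}
where
\begin{equation}\label{err}
\tn{\jx^5\Xi}+\tn{\xi_m}\le C\e^2(L+A)+O(h^{1/2}).
\end{equation}
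\end{lemma}

\myproof
Put $D_0=w*(\wh\Phi^*\wh\Phi)$ and $D_1=w*(\wh\Phi^*\eta)$. Then
\[
B-U\eta=(D_0+D_1+D_1^*)\,\eta+(D_1+D_1^*+U)\,\wh\Phi .
\]
Since $w$ and $\Phi$ decrease rapidly,
$\norm{D_0(x)}+\norm{D_1(x)}\le C\e^2\jx^{-9}$. So the first term, with the
weight $\jx^5$, is bounded by $C\e^2L$.

In the second term we move $\wh\Phi(x)$ to the left, at the cost $O(h)$. Its
norm is at most $C\e\jx^{-12}$. From $|w(x-y)|\le C\jx^4\langle y\rangle^{-4}$
we get
\[
\tn{D_1(x)}+\tn{U(x)}\le C\e\,\tn{w(x-\cdot)\eta}\le C\e\jx^4L .
\]
By \eqref{adj} the same bound holds for $D_1(x)^*$, up to $O(h^{1/2})$
uniformly in $x$. Hence
\[
\tn{\jx^5(B-U\eta)}\le C\e^2L+O(h^{1/2}).
\]
The decay of the $\phi_j$ gives $\tn{\jx^5\Pb U\eta}\le C\e^2L$. By
\eqref{Phi} and \eqref{husimi},
\[
\tn{\jx^5\big(\wh S-\textstyle\sum_{\I_+}\wh{z^m}G_m\big)}\le C\e^2A+O(h^{1/2}).
\]
These bounds and \eqref{adj} imply
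$\tn{r_j}+\tn{r_j^*}\le C(A+\e^2L)+O(h^{1/2})$.

For $|\zeta|\le2\e$, the first derivatives of $q$ and of $z^m$ are at most
$C\e^2$, and $|i\D z^m-(m\cdot e)z^m|\le C\e^2|z^m|$. The lemma now follows from
\eqref{eta0} and from \eqref{chain} with $f=z^m$.
\myendproof

\section{Bounds on the dispersive wave}

Put $\varrho=h^{1/2}+T^{-1/2}$.

\begin{theorem}\label{disp}
If $\la$ is sufficiently small, then $L+A=O(\varrho)$.
\end{theorem}

The proof uses a third quantity, which depends on a radius $R\ge1$:
\[
M^2=\tn{\langle x/R\rangle^{-3/2}\nabla\eta}^2
+R^{-2}\,\tn{\langle x/R\rangle^{-7/2}\eta}^2 .
\]
Note that $L\le RM$. We shall prove three inequalities among $L$, $A$ and $M$.
In the first two we read \eqref{eta1} as an equation for the $\F$-valued
function
\[
y(t,x)=e^{it\HH}\eta(x)\Psi_t ,\qquad \partial_ty=e^{it\HH}\dot\eta\,\Psi_t .
\]

\subsection{The Morawetz estimate}

\begin{lemma}\label{lemM}
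$M\le C(L+A)+O(\varrho)$.
\end{lemma}

\myproof
Let $f=\sqrt{R^2+|x|^2}$ and $\Mor=-i(2\nabla f\cdot\nabla+\Delta f)$. Then
\[
i[-\Delta,\Mor]=-4\,\nabla\cdot f''\nabla-\Delta^2f,\qquad
f''\ge R^{-1}\langle x/R\rangle^{-3},\qquad
-\Delta^2f=15R^{-3}\langle x/R\rangle^{-7}.
\]
The energy bound gives $\norm{y(t)}_{H^1}=O(1)$. So the average of
$\frac d{dt}(y,\Mor y)$ over $[0,T]$ is $O(1/T)$. We compute this average from
\eqref{eta1}.

The Laplacian contributes at least $R^{-1}M^2$. Since $|\nabla f|\le|x|/R$, the
term $i[V,\Mor]=-2\nabla f\cdot\nabla V$ contributes at least $-CR^{-1}L^2$.
The contribution of $U$ is the time average of
\[
-2\iint\nabla f(x)\cdot\nabla w(x-x')\,\norm{\eta(x')\eta(x)\Psi_t}^2dx\,dx' .
\]
We may exchange $\eta(x)$ and $\eta(x')$ at the cost $O(h)$. So this equals
\[
-\iint\big(\nabla f(x)-\nabla f(x')\big)\cdot\nabla w(x-x')\,
\norm{\eta(x')\eta(x)\Psi_t}^2dx\,dx'+O(h).
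\]
The first term is non-negative, because $f$ is convex and $w$ is radial and
non-increasing.

For the source terms we use $\tn{\jx^{-5}\Mor\eta}\le CR^{-1}(M+L)$ and
\eqref{err}. Altogether,
\[
M^2\le CL^2+C(M+L)\big(A+\e^2L+O(h^{1/2})\big)+O(\varrho^2).
\]
This implies the lemma.
\myendproof

\subsection{The local norm}

Let $\chi_R(x)=\chi_1(x/R)$ be a smooth cutoff, equal to one for $|x|\le R$
and to zero for $|x|\ge2R$. From the definition of $M$,
\begin{equation}\label{cut}
\begin{gathered}
\tn{[\chi_R,H_0]\eta}\le CR^{-1}M,\qquad \tn{\chi_RU\eta}\le CR\,\e^2M,\\
\tn{\jx^{-4}(1-\chi_R)\eta}\le CR^{-3}M .
\end{gathered}
\end{equation}

\begin{lemma}\label{lemL}
$L\le CR^{-1/2}M+CA+C_R\,\e^2M+O(\varrho)$.
\end{lemma}

\myproof
Apply Lemma \ref{smooth} to $\chi_Ry$ and divide by $T^{1/2}$. We put the terms
$[\chi_R,H_0]\eta$ and $\chi_RU\eta$ into $f_1$, and the other sources into
$f_2$. By \eqref{err} and \eqref{cut}, this gives the stated bound for
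$\tn{\jx^{-4}\Pc\chi_R\eta}$. The remainder
$\eta-\Pc\chi_R\eta=\Pc(1-\chi_R)\eta$ is controlled by the last bound in
\eqref{cut}.
\myendproof

\subsection{The Fermi golden rule}

\begin{lemma}\label{lemA}
For large $R$, $\ A\le CR^{-1/2}M+C_R\,\e(M+A)+O(\varrho)$.
\end{lemma}

\myproof
Fix $m\in\I_+$ and let $g=\Im(H_0-m\cdot e-i0)^{-1}G_m$. This function solves
$H_0g=(m\cdot e)g$ and is orthogonal to the $\phi_j$. The resolvent identity
gives $|g|\le C\jx^{-1}$, so its $L^2$ norm on $|x|\le2R$ is at most
$CR^{1/2}$. The numbers $c_n=(\chi_Rg,\Pc G_n)$, $n\in\I_+$, are bounded
uniformly in $R$, and $c_m\ge\Gamma_m/2$ for large $R$. Using A1, define
\[
X=(\chi_Rg,\eta)-\sum_{n\in\I_+,\ n\ne m}\frac{c_n}{(n-m)\cdot e}\,\wh{z^n}.
\]
Then $\tn X\le C_R(M+A)$. We have
\[
(\chi_Rg,H_0\eta)=(m\cdot e)(\chi_Rg,\eta)+(g,[\chi_R,H_0]\eta).
\]
So Lemma \ref{eqs} and \eqref{cut} give
\[
i\dot X=(m\cdot e)X+c_m\wh{z^m}+\xi,\qquad
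\tn\xi\le CR^{-1/2}M+C_R\,\e^2(M+A)+O(h^{1/2}).
\]
Together with \eqref{zm}, this shows that the observable
$X_1=\wh{z^m}{}^*X$ satisfies
\[
i\dot X_1=c_m\,\wh{z^m}{}^*\wh{z^m}+\wh{z^m}{}^*\xi-\xi_m^*X .
\]
We take the time average, use $\Av[\dot X_1]=O(1/T)$, and sum over $m$. The
result is
\[
A^2\le CR^{-1/2}MA+C_R\,\e^2(M+A)^2+O(h^{1/2})(M+A)+O(1/T).
\]
The lemma follows by Young's inequality.
\myendproof

\noindent{\bf Proof of Theorem \ref{disp}.}\quad
The three lemmas give
\[
L+A\le\big(CR^{-1/2}+C_R\,\e\big)(L+A)+O(\varrho).
\]
We choose first $R$ and then $\la_0$ so that the bracket is at most $1/2$.
\myendproof

Let $z_{(2)}$ be the second largest of the numbers $|z_0|,\dots,|z_d|$. By
\eqref{pair}, $z_{(2)}^p\le\sum_{\I_+}|z^m|$. Thus Theorem \ref{disp} and
\eqref{husimi} imply
\begin{equation}\label{axes}
\int z_{(2)}^{2p}\,d\nu\le\int\Big(\sum_{m\in\I_+}|z^m|\Big)^2d\nu=O(\varrho^2).
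\end{equation}
Here and below, functions of $z$ are integrated over $|\zeta|\le2\e$. So $\nu$
concentrates on the coordinate axes. The next two sections exclude all axes
except that of $z_0$.

\section{Normal form at an excited state}

This section concerns the classical equation \eqref{Har1}. We use the
coordinates $u=\Phi(z)+\eta$ with $\Pb\eta=0$, and a dot denotes the derivative
along the flow of \eqref{Har1}. The equations for $z$ and $\eta$ are
\eqref{chain} and \eqref{eta0}, without hats and without the terms $O(h)$.

Fix $j\ge1$. Write $z_j=\sqrt I\,e^{i\theta}$ and $z'=(z_k)_{k\ne j}$. The
$j$-th branch of excited states is $\{z'=0,\ \eta=0\}$. We decrease $I_0$ if
necessary, independently of $\la$, and assume $5\la_0<I_0$. Fix a non-negative
function $\chi\in C_0^\infty((0,I_0))$.

\begin{lemma}\label{NF}
There is a functional
\[
Z=Z_1(z)+\chi(I)\,\ell_I(e^{-i\theta}\eta),
\]
invariant under $u\mapsto e^{i\alpha}u$, with $Z_1$ smooth and supported in
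$I\in\supp\chi$, which has the following properties.

$(a)$ On the branch, $dZ=\chi(I)\,\ell_I(e^{-i\theta}du)$.

$(b)$ $\dot Z=\ka(I)Z+\rho_0+\rho_1+\rho_2$. Here $\rho_0$ is a smooth function
of $z$ of size $O(|z'|^{p+1})$. The term $\rho_1$ is linear in
$(\eta,\bar\eta)$, with coefficients in $\mathcal S$ which vanish for $z'=0$.
The term $\rho_2$ is a polynomial in $(\eta,\bar\eta)$ whose terms have degree
at least two. All three are supported in $I\in\supp\chi$.
\end{lemma}

\myproof
Let $Q=\Phi(\sqrt I\,\delta_j)$ and $v=e^{-i\theta}u-Q$. We start with
$Z^{(1)}=\chi(I)\ell_I(v)$. From \eqref{Har1},
\[
\dot v=\Lin v-i(\dot\theta+E)(Q+v)-\dot I\,\partial_IQ
+(\text{terms of degree $\ge2$ in }v).
\]
The quantities $v$, $\dot\theta+E$ and $\dot I$ vanish on the branch. By Lemma
\ref{mode}, $Z^{(1)}$ satisfies $(a)$, and $\dot Z^{(1)}-\ka Z^{(1)}$ vanishes
on the branch together with its differential. So $(b)$ holds for $Z^{(1)}$,
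except that we only have $\rho_0=O(|z'|^2)$.

We improve $\rho_0$ by adding functions of $z$ of size $O(|z'|^2)$. This
preserves $(a)$ and the stated forms of $\rho_1$ and $\rho_2$. Adding $f(z)$
changes $\rho_0$ by $(\mathcal X-\ka)f$, where $\mathcal X$ is the vector field
$\dot z$ evaluated at $\eta=0$. In the invariant variables $I$ and
$\beta=e^{-i\theta}z'$, this vector field is
\[
\dot I=O(|\beta|),\qquad \dot\beta=\Lambda(I)\beta+O(|\beta|^2),\qquad
\Lambda(I)=-i\,\mathrm{diag}(e_k-e_j)_{k\ne j}+O(I).
\]
The map $\Lambda(I)$ is real linear. The $2d$ numbers $\pm i(e_k-e_j)$ are
distinct, by A1 applied to the indices $2\delta_j-\delta_k$ and $\delta_l$.
Complex conjugation reverses time in \eqref{Har1} and commutes with $\Phi$, so
it anticommutes with $\Lambda(I)$. Hence the spectrum of $\Lambda(I)$ is
symmetric about the imaginary axis. For small $I$ each eigenvalue is the only
one near its limit, so it is purely imaginary.

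Consequently the operator $\Lambda\beta\cdot\partial_\beta$ has purely
imaginary spectrum on the homogeneous polynomials of degree $n$ in
$(\beta,\bar\beta)$. Since $\Re\ka>0$, the operator
$\Lambda\beta\cdot\partial_\beta-\ka$ is invertible there, smoothly in $I$. The
other parts of $\mathcal X$ raise the order of vanishing at $\beta=0$. So we can
remove successively the Taylor terms of $\rho_0$ of degrees $n=2,\dots,p$. The
coefficients of the corrections are supported in $\supp\chi$.
\myendproof

\section{Depletion of the excited states}

We now take arbitrary sequences $N\to\infty$, $\Psi\in\mathcal B_N$ and
$T\ge N$. The symbol $o(1)$ refers to this limit. Since $\varrho=O(h^{1/2})$,
Theorem \ref{disp} gives $L+A=O(h^{1/2})$.

\begin{theorem}\label{depl}
For $j\ge1$ and $\chi$ as in Section 6, $\ \int\chi(|z_j|^2)\,d\nu\to0$.
\end{theorem}

Choose $\tilde\chi\in C_0^\infty((0,I_0))$ equal to one near $\supp\chi$. On the
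support of $\tilde\chi(I)$ the amplitude $|z_j|$ is bounded below. So by
\eqref{pair}, $|z'|^p=O(\sum_{\I_+}|z^m|)$ there. From \eqref{axes} and
\eqref{husimi} we conclude that, for a symbol $f$ supported in this set,
\begin{equation}\label{small}
\tn{\wh f}=o(1)\ \text{ if } f=O(|z'|),\qquad
\tn{\wh f}=O(h^{1/2})\ \text{ if } f=O(|z'|^p).
\end{equation}

\subsection{The unstable observable}

We quantize the functional of Lemma \ref{NF}, placing the symbols to the left
of the fields, and call the result $Z$ again. It is a local observable which
preserves the particle number. We extend $\ka(I)$ from $\supp\chi$ to a smooth
function on $[0,I_0]$ with $\Re\ka\ge c>0$.

\begin{lemma}\label{Zeq}
We have $\dot Z=\wh\ka Z+\E$ and $\dot Z^*=\wh\ka^*Z^*+\E'$. Up to $O(h)$, each
of $\E$ and $\E'$ is a sum of terms $X_1^*DX_2$ with summable coefficients,
where, uniformly in the terms,
\begin{equation}\label{terms}
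\begin{gathered}
\norm D=O(1),\qquad \tn{X_1}=o(1),\qquad\tn{X_2}=O(h^{1/2}),\\
[X_i,Z]=O(h),\qquad [X_i,Z^*]=O(h).
\end{gathered}
\end{equation}
\end{lemma}

\myproof
We compute $\dot Z$ from \eqref{chain} and \eqref{eta0}. In this computation
the field equation is always paired with a Schwartz function, so all terms are
local observables. Up to the order of the factors, it is the classical
computation of Section 6. Hence $\E$ is a quantization of
$\rho_0+\rho_1+\rho_2$, up to $O(h)$. We choose the order of the factors as
follows.

By Taylor's formula, $\rho_0$ is a sum of products $f_1f_2$, with $f_1$ equal to
$\tilde\chi z_k$ or $\tilde\chi\bar z_k$ for some $k\ne j$, and
$f_2=O(|z'|^p)$. We take $X_1=\wh f_1^{\,*}$ and $X_2=\wh f_2$, and use
\eqref{small}.

Each term of $\rho_1$ contains such a factor $f_1$, and a factor $(g,\eta)$ or
$(g,\eta)^*$ with $g\in\mathcal S$. We take the latter as $X_2$. Its norm
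$\tn\cdot$ is $O(h^{1/2})$, by the bound on $L$ and \eqref{adj}.

Each term of $\rho_2$ contains either two such linear factors, which serve as
$X_1^*$ and $X_2$, or a factor $\int g\,\eta^*\eta\,dx$. In the second case we
take $X_1=X_2=\jx^{-4}\eta$, and put $\jx^8g$ and all other factors into $D$.

The sums are Hermite expansions, so the coefficients decrease rapidly. The
same argument applies to $\E'$, which quantizes the complex conjugate.
\myendproof

\subsection{The escape function}

Put
\[
K=Z^*Z+ZZ^*,\qquad G(s)=s(s+K)^{-1},\qquad h\le s\le1 .
\]
The operator $G(s)$ localizes to the region $|Z|^2\lesssim s$. If $Z^\sharp$
stands for $Z$ or $Z^*$, then
\begin{equation}\label{ZG}
\norm{Z^\sharp G(s)^{1/2}}\le s^{1/2}.
\end{equation}
Suppose that the commutators of $X$ with $Z$ and $Z^*$ are $O(h)$. Then $[X,K]$
is a sum of terms $Z^\sharp O(h)$ and $O(h)Z^\sharp$. From
$[X,G(s)]=-s^{-1}G(s)[X,K]G(s)$ and \eqref{ZG} we get
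\[
[X,G(s)]=O(hs^{-1/2}),\qquad [X,Z^\sharp G(s)]=O(h).
\]
Therefore, uniformly in $s$,
\begin{equation}\label{XG}
\tn{XG(s)}\le\tn X+O(h^{1/2}),\qquad
\tn{XZ^\sharp G(s)}\le s^{1/2}\tn X+O(h).
\end{equation}

\begin{lemma}\label{escape}
$\Av[1-G(h)]\to0$.
\end{lemma}

\myproof
For small $h$ we have $\wh\ka+\wh\ka^*\ge c$. So Lemma \ref{Zeq} gives
\[
\dot K\ge cK+2\Re\,(Z^*\E+Z\E').
\]
By \eqref{terms} and \eqref{XG}, each term of $\E$ satisfies
\[
\big|\Av[G(s)Z^*X_1^*DX_2G(s)]\big|
\le\norm D\ \tn{X_1ZG(s)}\ \tn{X_2G(s)}=o(1)\,(sh)^{1/2},
\]
uniformly in $s\in[h,1]$. By \eqref{ZG}, the remainder $O(h)$ obeys the same
bound. The terms with $\E'$ are estimated in the same way.

Now $\dot G(s)=-s^{-1}G(s)\dot KG(s)$ and $|\Av[\dot G(s)]|\le2/T$. Hence
\[
c\,\Av\Big[\frac{sK}{(s+K)^2}\Big]\le\frac2T+o(1)\Big(\frac hs\Big)^{1/2}.
\]
We integrate this against $ds/s$ over $[h,1]$ and obtain
\[
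c\,\Av\Big[\frac{(1-h)K}{(h+K)(1+K)}\Big]\le\frac{2\log(1/h)}T+o(1)=o(1).
\]
Since $K=O(1)$ and $1-G(h)=K(h+K)^{-1}$, the lemma follows.
\myendproof

\subsection{Proof of Theorem \ref{depl}}

Write $G=G(h)$. We have $(1-G)^2\le1-G$ and $GKG\le h(1-G)$. So Lemma
\ref{escape} gives
\begin{equation}\label{squeeze}
\tn{1-G}=o(1),\qquad \tn{ZG}+\tn{Z^*G}=o(h^{1/2}).
\end{equation}

Let $Y$ be the quantization of $\tilde\chi(I)e^{-i\theta}z_0$. This symbol is
$O(|z_j^2\bar z_0|)$, and $2\delta_j-\delta_0\in\I_+$. Hence
$\tn Y+\tn{Y^*}=O(h^{1/2})$ by \eqref{axes} and \eqref{husimi}. By \eqref{XG} the
same bound holds for $YG$ and $Y^*G$. With \eqref{squeeze} this yields
\begin{equation}\label{upper}
\big|\Av[\,G\,[Z,Y]\,G\,]\big|\le\tn{Z^*G}\ \tn{YG}+\tn{Y^*G}\ \tn{ZG}=o(h).
\end{equation}

On the other hand, $Y$ commutes with $\psi_{\rm c}$, so \eqref{calc} gives
\[
h^{-1}[Z,Y]=\wh b+X+O(h).
\]
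Here $X$ is a local observable linear in $(\eta,\eta^*)$, so $\tn X=o(1)$. The
symbol $b$ is the bracket of the two classical functionals, taken in $\zeta$ at
fixed $\Pc u$ and evaluated at $\eta=0$. It is supported in $I\in\supp\chi$. By
Lemma \ref{NF}$(a)$ and Lemma \ref{mode}, the differentials of the two
functionals in the $\zeta$ directions are, on this part of the branch,
\[
\chi(I)\big(-e^{i\theta}d\bar\zeta_0+O(I)\big)\qquad\text{and}\qquad
e^{-i\theta}d\zeta_0+O(I).
\]
The constants in $O(I)$ depend only on $V$ and $w$. Thus $b=\chi(I)(1+O(I))$ for
$z'=0$. If $I_0$ is small, it follows that $\Re b\ge\frac12\chi(I)-O(|z'|)$ for
$I\in\supp\chi$. Using \eqref{small} and \eqref{squeeze}, we get
\[
h^{-1}\Re\Av[\,G\,[Z,Y]\,G\,]=\int\Re b\,d\nu+o(1)
\ge\frac12\int\chi(|z_j|^2)\,d\nu-o(1).
\]
Comparison with \eqref{upper} proves the theorem.
\myendproof

\section{Reduced density matrices}

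\begin{lemma}\label{dens}
For every normalized $N$-particle state $\Psi$,
\[
\Big\|\la^k\gamma^{(k)}_\Psi-\int\Pi_k(\Phi(z))\,d\nu_\Psi\Big\|\loc
=O\big(\norm{\jx^{-4}\eta\Psi}+h\big).
\]
\end{lemma}

\myproof
Consider the vector $\psi(x_1)\cdots\psi(x_k)\Psi$ in $L^2(\R^{3k})\otimes\F$.
The partial trace over $\F$ of the associated rank one operator is
\[
h^kN(N-1)\cdots(N-k+1)\,\gamma^{(k)}_\Psi=(\la^k+O(h))\,\gamma^{(k)}_\Psi .
\]
Insert \eqref{eta} and the weights $\langle x_i\rangle^{-4}$. In each term
containing $\eta$, move one such factor to the right. This shows that the
weighted vector differs from the weighted vector
$\wh\Phi(x_1)\cdots\wh\Phi(x_k)\Psi$ by $O(\|\jx^{-4}\eta\Psi\|+h)$. The two
partial traces then differ by the same order in trace norm. By \eqref{calc} and a
Hermite expansion, the partial trace for the second vector, without weights, is
$\int\Pi_k(\Phi)\,d\nu_\Psi+O(h)$ in trace norm.
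\myendproof

\noindent{\bf Proof of Theorem \ref{main}.}\quad
For part (1) we may assume that $N$ is large and $T\ge1$, since the left side of
\eqref{part1} is bounded. Let $z^\flat$ be obtained from $z$ by keeping the first
coordinate of largest modulus and setting the others to zero. Then
$\e^{-1}\Phi(z^\flat)$ is a nonlinear bound state of \eqref{Har}, and
\[
\mathrm{Tr}\,\big|\Pi_k(\Phi(z))-\Pi_k(\Phi(z^\flat))\big|=O(z_{(2)}).
\]
Let $\pi_t$ be the image of $\nu_{\Psi_t}$, conditioned on $|\zeta|\le2\e$, under
the map $z\mapsto\e^{-1}\Phi(z^\flat)$. By Lemma \ref{dens}, the left side of
\eqref{part1} is $O(L+h+\int z_{(2)}\,d\nu)$. By Theorem \ref{disp},
\eqref{axes} and H\"older's inequality, this is $O(\varrho^{1/p})$. This proves
part (1).

For part (2), take any sequences $N\to\infty$, $\Psi\in\mathcal B_N$ and
$T\ge N$. The cutoff $\chi$ in Theorem \ref{depl} is arbitrary, and
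$|z_j|^2\le5\la<I_0$ for $|\zeta|\le2\e$. Hence
\[
\int\sum_{j\ge1}|z_j|\,d\nu\to0 .
\]
By the definition of $Q_a$, we have $\Pi_k(\Phi(z))=\la^k\Pi_k(Q_a)$ with
$a=|\zeta|^2/\la$ when $z$ lies on the $z_0$ axis. The operator $\Pi_k(Q_a)$
depends smoothly on $a\in[0,4]$. So for all $|\zeta|\le2\e$, in trace norm,
\[
\Pi_k(\Phi(z))=\la^k\,\Pi_k\big(Q_{|\zeta|^2/\la}\big)
+O\Big(\sum_{j\ge1}|z_j|\Big).
\]
By Lemma \ref{dens} and \eqref{Gamma}, the time average in \eqref{part2} is
therefore
\[
O\Big(L+h^{1/2}+\int\sum_{j\ge1}|z_j|\,d\nu\Big)=o(1).
\]
Since the sequences were arbitrary, the convergence is uniform in $\Psi$ and $T$.
\myendproof

\end{document}
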